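\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*),noitemsep}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{The second moment method finds every detection threshold\\ to within $\sqrt2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A signal drawn from a known prior is observed in Gaussian noise. The standard way to show that it cannot be detected is to bound the second moment of the likelihood ratio, after discarding atypical signals if necessary. We prove a converse: for \emph{every} prior, in every dimension, the true detection threshold is at most $\sqrt2$ times the one this method certifies. The constant is optimal. It is the gap that Banks, Moore, Vershynin, Verzelen and Xu met in sparse PCA, submatrix localization and clustering. For the $p$th moment the factor is $\sqrt p$, so moments of order $p\downarrow1$ give the threshold exactly.
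We also determine, to within $\sqrt2$, the reconstruction threshold of every prior and the minimax detection threshold of every set of signals. For symmetric priors we show that a large low-degree likelihood ratio always yields a successful low-degree test, at the same cost. In random graphs, we determine the detection threshold of every planted subgraph to within a factor of $4$. The proofs build a test from the pairs of signals that make the second moment large, and analyze it by reverse hypercontractivity.
\end{abstract}

\noindent{\small\emph{Keywords}: second moment method, detection thresholds, minimax testing, reverse hypercontractivity, planted models}

\section{Introduction}
\label{sec:intro}

Sparse PCA, submatrix localization, clustering, tensor PCA and the search for a path or a cluster in a noisy network are all instances of one problem. We observe
\begin{equation}\label{eq:model}
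X=\lambda S+W ,
\end{equation}
where the signal $S\in\R^N$ has a known prior $\nu$, the noise $W$ is an independent standard Gaussian vector, and $\lambda\ge0$ is the signal strength. All the structure of the problem is in $\nu$. Write $\P_\lambda$ for the law of $X$, the \emph{planted model}, and $\Q$ for the law of $W$, the \emph{null model}. In asymptotic statements $N$ and $\nu$ depend on an index $n\to\infty$, while $\lambda$ is fixed. There are two basic tasks.

\begin{definition}[Detection]
The risk is $R(\lambda)=\inf_\psi\,[\Q(\psi=1)+\P_\lambda(\psi=0)]$, the infimum being over all tests $\psi:\R^N\to\{0,1\}$. Detection is possible at $\lambda$ if $R(\lambda)\to0$. The detection threshold $\lambda_c$ is the infimum of such $\lambda$.
\end{definition}

\begin{definition}[Reconstruction]
Suppose $\E\|S\|^2=O(n)$. Reconstruction is possible at $\lambda$ if some estimator $\widehat S(X)$ has $\E\|\widehat S\|^2=O(n)$ and $\liminf \E\inner{S}{\widehat S}/n>0$. The reconstruction threshold $\lambda_{\rm rec}$ is the infimum of such $\lambda$.
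\end{definition}

The standard tool for bounding these thresholds from below is the identity
\begin{equation}\label{eq:second}
\E_\Q\Big(\frac{\dd\P_\lambda}{\dd\Q}\Big)^2=\E\,\e^{\lambda^2\inner{S}{S'}} ,
\end{equation}
where $S'$ is an independent copy of $S$. If this quantity is bounded, both tasks are impossible. Its appeal is that it depends only on the \emph{overlap} $\inner{S}{S'}$. Its drawback is that it can be dominated by rare events, so that its divergence seems to prove nothing. Upper bounds on the thresholds have therefore come from separate arguments, tailored to each prior.

Banks, Moore, Vershynin, Verzelen and Xu~\cite{BMVVX} carried out both steps for three low-rank models. In each, their first moment upper bound and their second moment lower bound were asymptotically a factor of $\sqrt2$ apart, when the signal was very sparse or the number of groups was large. For two of the models they closed the gap by conditioning on the noise. This raises a general question. How wrong can the second moment method be? Put differently, does the overlap determine the threshold of an arbitrary prior, at least up to a constant?

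We show that it does, and that the factor found in~\cite{BMVVX} is the worst possible. If $\lambda_2$ is the threshold certified by~\eqref{eq:second}, with the best choice of signals to discard, then
\[
\lambda_2\le\lambda_c\le\sqrt2\,\lambda_2
\]
for every sequence of priors. No independence, rank, sparsity or moment assumption is needed. For priors with a transitive symmetry nothing has to be discarded, so a single overlap computation bounds the threshold on both sides. The same argument gives an exact characterization of $\lambda_c$ by fractional moments. It also applies to reconstruction, to minimax testing against an arbitrary set, to low-degree polynomial tests, and to planted structures in random graphs. We state the results in \S\ref{sec:results}, explain the method in \S\ref{sec:techniques}, and give the proofs in \S\ref{sec:proofs}.

Since~\cite{BMVVX}, exact thresholds have been found for spiked matrices whose factors have independent rows~\cite{BDMKLZ,LM,EKJ}. Those proofs use the cavity and interpolation methods, which depend on that structure. For general priors the problem goes back to Ingster's work on minimax testing~\cite{IS}. It was posed for arbitrary families of subsets by Addario-Berry, Broutin, Devroye and Lugosi~\cite{ABDL}, whose bounds match in a number of examples. Matching bounds are also known for convex cones~\cite{WWG}. We know of no earlier characterization, even up to an unspecified constant, that holds for all priors or all sets.

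Three other lines of work are close in spirit. On trees, percolation is characterized by a capacity, that is, by the best weighted second moment~\cite{Lyons}. In Gaussian multiplicative chaos, the critical parameter of a log-correlated field is $\sqrt2$ times the endpoint of the $L^2$ phase~\cite{Kahane}. For general fields, Shamov~\cite{Shamov} related subcritical chaos to absolutely continuous random shifts, and showed that the overlap has all polynomial moments after a change of measure; our theorem gives exponential moments in the finite-dimensional setting. Finally, the Kahn--Kalai theorems~\cite{FKNP,PP} show that moment calculations locate every containment threshold up to a logarithm. Our results are analogues for detection, with no logarithm.

\section{Models and results}
\label{sec:results}

Throughout, $P_s$ is the law of $s+W$, and logarithms are natural. For a set $A$ with $\nu(A)>0$, let $\P_\lambda^A$ be the planted model with $S$ conditioned to lie in $A$. We measure moments by the R\'enyi divergences
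\[
D_p(\lambda,A)=\frac1{p-1}\log\E_\Q\Big(\frac{\dd\P^A_\lambda}{\dd\Q}\Big)^p \qquad (p>1).
\]
We write $D_1$ for the Kullback--Leibler divergence, and omit $A$ when $A=\R^N$. Thus $\e^{D_2(\lambda,A)}$ is the right side of~\eqref{eq:second} conditioned on $S,S'\in A$. The moment method rests on the standard bound
\begin{equation}\label{eq:lower}
R(\lambda)\ge\tfrac12\,\nu(A)\,\e^{-D_p(\lambda,A)}\qquad(p\ge1).
\end{equation}

\subsection{Arbitrary priors}

Our main theorem splits any prior into a part with a bounded moment and a part that one test detects. It is non-asymptotic and does not involve the dimension.

\begin{theorem}\label{thm:main}
Let $\nu$ be any probability measure on $\R^N$, and let $\lambda\ge0$, $p>1$, $0<\rho<1/\sqrt p$ and $M\ge1$. Put $a=1-p\rho^2$. There are a Borel set $A\subset\R^N$ and a test $\psi$ such that
\begin{enumerate}
\item either $\nu(A)=0$, or $D_p(\rho\lambda,A)\le\log\big(M/\nu(A)\big)$;
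\item $\Q(\psi=1)\le M^{-a}$, and $P_{\lambda s}(\psi=0)\le M^{-a}$ for every $s\notin A$.
\end{enumerate}
\end{theorem}

Say that \emph{the $p$th moment method succeeds at $\lambda$} if there is a $\delta>0$ such that, for infinitely many $n$, some set $A$ has $\nu(A)\ge\delta$ and $D_p(\lambda,A)\le1/\delta$. By~\eqref{eq:lower}, detection is then impossible. Let $\lambda_p$ be the supremum of such $\lambda$.

\begin{theorem}\label{thm:threshold}
For every sequence of priors and every $p>1$,
\begin{equation}\label{eq:sandwich}
\lambda_p\le\lambda_c\le\sqrt p\,\lambda_p .
\end{equation}
In particular $\lambda_c=\lim_{p\downarrow1}\lambda_p$. There is a sequence of priors with $\lambda_c=1$ and $\lambda_p=1/\sqrt p$ for all $p>1$. Moreover:
\begin{enumerate}
\item If $\P_\lambda$ is contiguous to $\Q$ and $\lambda'<\lambda/\sqrt p$, then for every $\eps>0$ there are sets $A$ with $\liminf\nu(A)\ge1-\eps$ and $D_p(\lambda',A)=O(1)$.
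\item If $R(\lambda)\to1$ and $\lambda'<\lambda/\sqrt2$, then there are sets $A$ with $\nu(A)\to1$ and $D_2(\lambda',A)\to0$.
\end{enumerate}
\end{theorem}

By H\"older's inequality, the conclusions of (1) and (2) imply the respective hypotheses at $\lambda'$. So the second moment also locates, to within $\sqrt2$, the point where contiguity ends and the point where tests begin to beat random guessing. The conditioning is always on the signal alone, never on the noise. For $p<2$ the moments usually have no closed form, so the exact characterization is structural rather than a formula.

\subsection{Symmetric priors}

Call $\nu$ \emph{symmetric} if it is the invariant measure on an orbit of a closed group of orthogonal transformations. Examples include the indicator of a uniformly random clique, matching, or copy of any fixed graph, and tensor powers of a uniformly random unit vector. Here no conditioning is needed.

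\begin{theorem}\label{thm:symmetric}
Let $\nu$ be symmetric, $p\ge1$ and $0<\rho<1/\sqrt p$. Then
\begin{equation}\label{eq:sym}
\tfrac12\,\e^{-D_p(\lambda)}\le R(\lambda)\le2\,\e^{-(1-p\rho^2)D_p(\rho\lambda)}
\qquad\text{and}\qquad
D_p(\lambda/\sqrt p)\le D_1(\lambda).
\end{equation}
For a sequence of symmetric priors, if $\liminf R(\lambda)>0$ then $\P_{\lambda'}$ and $\Q$ are mutually contiguous for every $\lambda'<\lambda$.
\end{theorem}

Taking $p=2$ and $\rho=1/2$ gives the explicit estimate
\[
\frac{1}{2\,\E\,\e^{\lambda^2\inner S{S'}}}\ \le\ R(\lambda)\ \le\ \frac{2}{\sqrt{\E\,\e^{\lambda^2\inner S{S'}/4}}}\ .
\]
For a single known signal $s$, the right side is $2\e^{-\lambda^2\|s\|^2/8}$, which has the optimal exponent. Taking $p=1$ shows that the detection threshold of a symmetric prior is exactly where the Kullback--Leibler divergence starts to diverge.

Theorem~\ref{thm:symmetric} explains the constants in~\cite{BMVVX}. In their sparse PCA model, $v$ is uniform among vectors with $\gamma n$ nonzero entries, each $\pm\gamma^{-1/2}$, and $S=vv^\top/\sqrt{2n}$ lies in the space of symmetric matrices. Let $h$ be the binary entropy. The single term $v'=v$ makes~\eqref{eq:second} diverge once $\lambda^2/2>h(\gamma)+\gamma\log2$. Hence
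\[
\lambda_c\le2\sqrt{h(\gamma)+\gamma\log2}\,,
\]
which is their first moment bound. Their lower bounds show that both ends of~\eqref{eq:sandwich} occur in this model when $p=2$. We have $\lambda_c=\lambda_2=1$ for $\gamma>0.6$, while $\lambda_c/\lambda_2\to\sqrt2$ as $\gamma\to0$. In submatrix localization with $k$ blocks, $\|S\|^2=n(k-1)/2k^2$ and $S'=S$ with probability at least $k^{-n}$. The same reasoning gives their bound $2k\sqrt{\log k/(k-1)}$. Their clustering prior has Gaussian centers and is not symmetric, but it is covered by Theorem~\ref{thm:threshold}.

\subsection{Reconstruction}

The corresponding quantity for reconstruction is an entropic transport problem from the prior to itself:
\begin{equation}\label{eq:energy}
\calE(\lambda)=\sup_\pi\big\{\lambda^2\,\E_\pi\inner{S_1}{S_2}-I_\pi(S_1;S_2)\big\}.
\end{equation}
Here $\pi$ ranges over couplings of two copies $S_1,S_2$ of $S$, and $I_\pi$ is their mutual information. Without the constraint on the marginals, the supremum of overlap minus relative entropy to $\nu\otimes\nu$ would be $D_2(\lambda)$, by the Gibbs variational principle. For a symmetric prior the maximizer already has the right marginals, so $\calE=D_2$.

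\begin{theorem}\label{thm:rec}
For every prior with $\E\|S\|^2<\infty$,
\begin{equation}\label{eq:KL}
\calE(\lambda/\sqrt2)\le D_1(\lambda)\le\calE(\lambda).
\end{equation}
If $\E\|S\|^2=O(n)$ and $\lambda_\calE=\inf\{\lambda:\liminf\calE(\lambda)/n>0\}$, then $\lambda_\calE\le\lambda_{\rm rec}\le\sqrt2\,\lambda_\calE$.
\end{theorem}

The upper bound in~\eqref{eq:KL} is a weighted form of the inequality $D_1\le D_2$, which~\cite{BMVVX} used to rule out reconstruction. The new part is the lower bound. For a symmetric prior it says that an exponentially large second moment at $\lambda$ guarantees reconstruction at $\sqrt2\lambda$.

\subsection{Minimax detection and low-degree tests}

Now let the signal be an unknown element of a nonempty set $\calS\subset\R^N$. The minimax risk is
\[
R^*(\calS)=\inf_\psi\Big[\Q(\psi=1)+\sup_{s\in\calS}P_s(\psi=0)\Big].
\]
For $d\in\{0,1,2,\dots\}\cup\{\infty\}$ define
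\[
\calM_d(\calS)=\inf_\nu\ \E\sum_{j=0}^d\frac{\inner S{S'}^j}{j!}\,,
\]
where $\nu$ ranges over finitely supported priors on $\calS$. Thus $\calM_\infty$ is the best second moment. For finite $d$, the expectation is the squared norm of the degree-$d$ likelihood ratio~\cite{KWB}.

\begin{theorem}\label{thm:minimax}
For every $\calS$, every $d$ and every $0<\rho<1/\sqrt2$,
\[
\frac1{2\calM_\infty(\calS)}\le R^*(\calS)\le 2\,\calM_d(\rho\calS)^{-(1-2\rho^2)} .
\]
If $d$ is finite, the upper bound is achieved by thresholding a polynomial of degree at most $2d$. If $\calS$ is the support of a symmetric prior, that prior gives the value of $\calM_d$, and for finite $d$ the polynomial is determined by its moments of order at most $d$.
\end{theorem}

Ingster's method~\cite{IS} proves minimax lower bounds by choosing a prior and computing~\eqref{eq:second}. Theorem~\ref{thm:minimax} shows that the method is complete up to $\sqrt2$. For instance, let $\Theta$ be star-shaped about the origin, as is any convex set containing it, and let $\Theta_u=\{s\in\Theta:\|s\|\ge u\}$. Since $\rho\Theta_u\subset\Theta_{\rho u}$, whenever $\Theta_u$ is nonempty we get
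\[
\frac1{2\calM_\infty(\Theta_u)}\le R^*(\Theta_u)\le2\,\calM_\infty(\Theta_{\rho u})^{-(1-2\rho^2)} .
\]
This determines the minimax separation radius of every such set up to a constant factor.

For finite $d$ the theorem is algorithmic. The low-degree method~\cite{KWB} predicts that a problem is hard when the degree-$d$ likelihood ratio is bounded, and easy when it diverges. Recent work has derived rigorous consequences of the first condition~\cite{HKKLMT}, and has amplified weak tests to strong ones in Gaussian models~\cite{NW}. Theorem~\ref{thm:minimax} proves the second prediction for every symmetric prior, at the cost of a factor $\sqrt2$. If the norm diverges at $\lambda$, then a polynomial with $N^{O(d)}$ terms detects at every $\lambda'>\sqrt2\lambda$. We prove no computational lower bounds here.

\subsection{Random graphs and other product spaces}

Let $\Q=\bigotimes_eQ_e$ be a product measure with full support on a finite product of finite sets. Each signal $s$, from a finite set, specifies a product measure $P_s=\bigotimes_eP_{s,e}$. We weaken the signal by resampling from the null model:
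\[
P_s^\rho=\bigotimes_e\big(\rho P_{s,e}+(1-\rho)Q_e\big).
\]

\begin{theorem}\label{thm:product}
Let $C\ge1$, and suppose that each $P_{s,e}$ either is a point mass or satisfies $P_{s,e}\le CQ_e$. Let $p>1$ and $0<\rho<1$, and suppose that
\[
a=1-\frac{pC\rho}{C\rho+1-\rho}>0 .
\]
Then for every prior and every $M\ge1$, both conclusions of Theorem~\ref{thm:main} hold with this $a$, and with $P_s$ and $P_s^\rho$ in place of $P_{\lambda s}$ and $P_{\rho\lambda s}$.
\end{theorem}

This covers every stochastic block model whose edge and non-edge probabilities are at most a constant times those of the null model, with any number of groups and any prior on the labels. It also covers planted subgraphs, where the point masses are the planted edges. Their detection has been analyzed in several density regimes and for several classes of graphs; see~\cite{EH} and its references. One formula handles all graphs and all densities.

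\begin{corollary}\label{cor:subgraph}
Let $H$ and $H'$ be the edge sets of independent, uniformly random copies of any fixed graph in the complete graph $K_n$. Put $\calM(q)=\E\,q^{-|H\cap H'|}$, and let $R(q)$ be the risk of testing $G(n,q)$ against $G(n,q)\cup H$. If $0<q<1$, $0<\rho<1/2$ and $q'/(1-q')=\rho^{-2}q/(1-q)$, then
\[
\frac1{2\calM(q)}\le R(q)\le2\,\calM(q')^{-(1-2\rho)} .
\]
\end{corollary}

So the second moment gives the detection threshold for the odds $q/(1-q)$ to within a factor of $4$. We do not claim that this constant is optimal.

\section{Proof techniques}
\label{sec:techniques}

This section describes the ideas for $p=2$ and $\lambda=1$. Let $\ell_s(x)=\e^{\inner sx-\|s\|^2/2}$ be the density of $P_s$ with respect to $\Q$. Let
\[
T_\rho f(x)=\E f\big(\rho x+\sqrt{1-\rho^2}\,W\big)
\]
be the Gaussian noise operator, which satisfies $T_\rho\ell_s=\ell_{\rho s}$.

\subsection{From a large second moment to a test}

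Since $\ell_s\ell_{s'}=\e^{\inner s{s'}}\ell_{s+s'}$, a pair of signals contributes to the second moment through data centered at $s+s'$. The planted model does not typically produce such data. This is why the second moment can be misleading.

We can move this contribution to a place that the planted model does visit. Take the likelihood ratio $L=\E\,\ell_{\rho S}$ of a weaker signal, square it, and apply noise:
\begin{equation}\label{eq:midpoint}
T_\rho(L^2)=\E\Big[\e^{\rho^2\inner S{S'}}\,\ell_{\rho^2(S+S')}\Big].
\end{equation}
As $\rho$ approaches $1/\sqrt2$, this becomes a likelihood ratio for the \emph{midpoint} $(S+S')/2$, with pairs weighted as in the second moment. The statistic~\eqref{eq:midpoint} is our test.

\subsection{Reverse hypercontractivity}

Under the null model the test is controlled by its first moment, which is $\E_\Q L^2$. Under the planted model we need more than a large mean: the statistic must be large with high probability. Reverse hypercontractivity gives this, by bounding a negative moment of $T_\rho f$ in terms of the mean of $\sqrt f$. For $f=L^2$ that mean is $\E_{P_{\rho s}}L$, which is again an overlap computation. For a symmetric prior it equals $\E_\Q L^2$. So the statistic is typically at most about $\E_\Q L^2$ under the null model, and at least about the square of this under the planted model.

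The idea of smoothing a test and then applying reverse hypercontractivity is due to Liu, van Handel and Verd\'u~\cite{LHV}, who used it to prove strong converses for memoryless problems. We apply it to a power of a mixture likelihood ratio, to prove achievability.

\subsection{Choosing which signals to discard}

For a general prior, $\E_{P_{\rho s}}L$ depends on $s$, and may be large for only a few signals. We even it out by reweighting the prior, maximizing its retained mass minus a multiple of its second moment. This is the equilibrium problem of potential theory. Its optimality conditions give Theorem~\ref{thm:main}: the signals of low potential are kept in full and have a bounded moment, and every other signal has high potential and is detected. Theorems~\ref{thm:rec} and~\ref{thm:minimax} use two variants of this problem.

\section{Proofs}
\label{sec:proofs}

\subsection{Notation and preliminary lemmas}

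For $f\ge0$ and a probability measure $\mu$, write $\|f\|_{u,\mu}=(\E_\mu f^u)^{1/u}$ for $u\ne0$, and $\|f\|_{0,\mu}=\exp\E_\mu\log f$. We use the following published inequalities.

\begin{lemma}[Reverse hypercontractivity]\label{lem:rhc}
Let $0<\theta<1$, $r\ge0$ and $f\ge0$.
\begin{enumerate}
\item \textup{(Borell~\cite{Borell})} If $\Q$ is the standard Gaussian measure and $\rho^2\le(1-\theta)/(1+r)$, then $\|T_\rho f\|_{-r,\Q}\ge\|f\|_{\theta,\Q}$.
\item \textup{(Mossel, Oleszkiewicz and Sen~\cite{MOS})} Let $\mu$ be a product of finite probability spaces. Let $T$ keep each coordinate independently with probability $\rho$, and otherwise resample it from its marginal. If $\rho\le(1-\theta)/(1+r)$, then $\|Tf\|_{-r,\mu}\ge\|f\|_{\theta,\mu}$.
\end{enumerate}
\end{lemma}

The next lemma supplies all of our Gaussian tests.

\begin{lemma}\label{lem:test}
Let $p>1$ and $\theta=1-1/p$, and let $f\ge0$ satisfy $\E_\Q f\le1$.
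\begin{enumerate}
\item Let $0<\rho<1/\sqrt p$, $a=1-p\rho^2$ and $B>0$. The test $\psi=\one\{T_\rho f\ge B^a\}$ has $\Q(\psi=1)\le B^{-a}$. It has $P_s(\psi=0)\le B^{-a}$ for every $s$ such that $\|f\|_{\theta,P_{\rho s}}\ge B$.
\item Let $\rho=1/\sqrt p$, let $\nu$ have compact support, and suppose $|\log f(x)|=O(1+\|x\|)$. Then
\[
D_1(\lambda)\ge\int\log\|f\|_{\theta,P_{\rho\lambda s}}\,\nu(\dd s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $r\ge0$ by $1+r=1/(p\rho^2)$, so that $\rho^2=(1-\theta)/(1+r)$. For fixed $s$ put $f_s(x)=f(\rho s+x)$. Then $T_\rho f(s+x)=T_\rho f_s(x)$, and Lemma~\ref{lem:rhc}(1) applied to $f_s$ gives
\begin{equation}\label{eq:shifted}
\|T_\rho f\|_{-r,P_s}\ge\|f\|_{\theta,P_{\rho s}} .
\end{equation}
Also $\E_\Q T_\rho f=\E_\Q f\le1$.

In case (1), $r>0$ and $a=r/(1+r)$. Markov's inequality gives $\Q(\psi=1)\le B^{-a}$ and
\[
P_s(\psi=0)\le B^{ar}\,\E_{P_s}(T_\rho f)^{-r}\le B^{ar-r}=B^{-a}.
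\]

In case (2), $r=0$ and all the logarithms are integrable. Jensen's inequality gives $D_1(\lambda)\ge\E_{\P_\lambda}\log g$ for any $g>0$ with $\E_\Q g\le1$. Take $g=T_\rho f$, and apply~\eqref{eq:shifted} to each signal $\lambda s$.
\end{proof}

We also record why~\eqref{eq:lower} holds. If $L$ and $L^A$ are the densities of $\P_\lambda$ and $\P_\lambda^A$, then $L\ge\nu(A)L^A$. Hence
\[
R(\lambda)=\E_\Q\min(L,1)\ge\nu(A)\,\E_\Q\min(L^A,1)\ge\tfrac12\nu(A)\,\e^{-D_1(\lambda,A)}
\]
by the Bretagnolle--Huber inequality~\cite[Lemma 2.6]{Tsybakov}, and $D_1\le D_p$. This argument applies to any mixture model. Finally, $R(\lambda)$ is nonincreasing in $\lambda$, since adding noise and rescaling maps $\P_\lambda$ to $\P_{\rho\lambda}$ and preserves $\Q$.

\subsection{Arbitrary priors}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a measurable weight $w:\R^N\to[0,1]$, define
\[
L_w=\int w(s)\,\ell_{\rho\lambda s}\,\nu(\dd s),\qquad
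J(w)=\int w\,\dd\nu-\frac{\E_\Q L_w^p}{pM^{p-1}}\ \in[-\infty,1].
\]

\emph{Existence of a maximizer.} The weights form a weakly compact convex subset of $L^2(\nu)$, and $J$ is concave. If $w_k\to w$ in $L^2(\nu)$, then $L_{w_k}\to L_w$ in $L^1(\Q)$, so $\limsup J(w_k)\le J(w)$ by Fatou's lemma. A concave upper semicontinuous function is weakly upper semicontinuous. Hence $J$ has a maximizer, which we now call $w$. Since $J(w)\ge J(0)=0$, we have $L_w\in L^p(\Q)$.

\emph{Optimality conditions.} Define the potential
\[
U(s)=\E_\Q\big[\ell_{\rho\lambda s}\,L_w^{p-1}\big]=\E_{P_{\rho\lambda s}}L_w^{p-1},
\]
which is finite by H\"older's inequality. Let $F\subset\R^N$ be a bounded Borel set. The norms $\|\ell_{\rho\lambda s}\|_{p,\Q}$ are bounded on $F$, so $L_{\one_F}\in L^p(\Q)$. We may therefore differentiate $J$ at $t=0^+$ along the admissible weights $w+t(1-w)\one_F$ and $w-tw\one_F$. This gives
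\[
\int_F(1-w)\Big(1-\frac U{M^{p-1}}\Big)\dd\nu\le0,\qquad
\int_Fw\Big(1-\frac U{M^{p-1}}\Big)\dd\nu\ge0 .
\]
As $F$ is arbitrary, $\nu$-almost everywhere we have $w=1$ where $U<M^{p-1}$, and $w=0$ where $U>M^{p-1}$. In particular,
\begin{equation}\label{eq:energybound}
\E_\Q L_w^p=\int wU\,\dd\nu\le M^{p-1}.
\end{equation}
Set $A=\{s:U(s)<M^{p-1}\}$.

\emph{The moment on $A$.} Since $w=1$ almost everywhere on $A$, we have $L_{\one_A}\le L_w$. Therefore
\[
\E_\Q L_{\one_A}^p\le\E_\Q\big[L_{\one_A}L_w^{p-1}\big]=\int_AU\,\dd\nu\le M^{p-1}\nu(A).
\]
If $\nu(A)>0$, the density of $\P^A_{\rho\lambda}$ is $L_{\one_A}/\nu(A)$. This proves (1).

\emph{The test off $A$.} Let $f=L_w^p/M^{p-1}$ and $\theta=1-1/p$. By~\eqref{eq:energybound}, $\E_\Q f\le1$. For every $s\notin A$,
\[
\|f\|_{\theta,P_{\rho\lambda s}}=\frac{U(s)^{p/(p-1)}}{M^{p-1}}\ge M .
\]
Lemma~\ref{lem:test}(1) with $B=M$ proves (2).
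\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The inequality $\lambda_p\le\lambda_c$ follows from~\eqref{eq:lower} and the monotonicity of $R$. For the other inequality, let $\lambda<\lambda_c$ and $\rho<1/\sqrt p$. There is a $\delta>0$ such that $R(\lambda)\ge3\delta$ for infinitely many $n$. Apply Theorem~\ref{thm:main} with $M^{-a}=\delta$. Its test shows that $R(\lambda)\le2\delta+\nu(A)$. So for these $n$ we have $\nu(A)\ge\delta$ and $D_p(\rho\lambda,A)\le\log(M/\delta)$. Thus $\lambda_p\ge\rho\lambda$, which proves~\eqref{eq:sandwich}.

\emph{Contiguity.} Let $\rho=\lambda'/\lambda$; the case $\lambda'=0$ is trivial. By contiguity there is an $\eta\in(0,1/2)$ such that, for all large $n$, every event with $\Q$-probability at most $\eta$ has $\P_\lambda$-probability at most $\eps/2$. Apply Theorem~\ref{thm:main} with $M^{-a}=\eta$. Then
\[
\tfrac12\,\nu(A^c)\le\P_\lambda(\psi=1)\le\eps/2 .
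\]
Together with part (1) of that theorem, this proves (1).

\emph{Vanishing advantage.} Choose $p>2$ with $\lambda'<\lambda/\sqrt p$. The hypothesis $R(\lambda)\to1$ implies contiguity, so (1) provides sets $A$ for each $\eps\in(0,1)$. Let $L_{\one_A}$ be $\nu(A)$ times the density of $\P^A_{\lambda'}$. It is bounded in $L^p(\Q)$, so its square is uniformly integrable. It is also at most the density of $\P_{\lambda'}$, which tends to $1$ in probability because $R(\lambda')\to1$. Hence $\limsup\E_\Q L_{\one_A}^2\le1$, and $\limsup D_2(\lambda',A)\le-2\log(1-\eps)$. Letting $\eps\to0$ slowly with $n$ proves (2).

\emph{Sharpness.} Let $\nu$ be uniform on the $n$ vectors $s_i=\sqrt{2\log n}\,e_i\in\R^n$. The likelihood ratios $Z_i=\ell_{\lambda s_i}$ are independent under $\Q$, with mean $1$ and $\E_\Q Z_i^p=n^{p(p-1)\lambda^2}$. If $A$ contains $m\ge1$ of the vectors, then
\[
\e^{(p-1)D_p(\lambda,A)}\ge m^{1-p}\,\E_\Q Z_1^p\ge n^{(p-1)(p\lambda^2-1)} .
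\]
So $\lambda_p\le1/\sqrt p$ for all $p>1$. Conversely, let $L=n^{-1}\sum_iZ_i$ and $1<p\le2$. By subadditivity of $t\mapsto t^{p-1}$, independence and Jensen's inequality,
\[
\E_\Q L^p=\E_\Q\big[Z_1L^{p-1}\big]\le n^{1-p}\,\E_\Q Z_1^p+1 .
\]
This is bounded when $p\lambda^2\le1$. Letting $p\downarrow1$ gives $\lambda_c\ge1$. Now~\eqref{eq:sandwich} forces $\lambda_c=1$ and $\lambda_p=1/\sqrt p$ for every $p>1$.
\end{proof}

\subsection{Symmetric priors}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
The lower bound on $R$ is~\eqref{eq:lower}. Suppose first that $p>1$, and let $L$ be the density of $\P_{\rho\lambda}$. Both $L$ and $\Q$ are invariant under the group, so $\E_{P_{\rho\lambda s}}L^{p-1}$ is constant on the orbit. Its average over $\nu$ is $\E_\Q L^p$. With $f=L^p/\E_\Q L^p$ and $\theta=1-1/p$, we get
\[
\|f\|_{\theta,P_{\rho\lambda s}}=(\E_\Q L^p)^{1/(p-1)}=\e^{D_p(\rho\lambda)}
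\]
for every $s$ in the orbit. Lemma~\ref{lem:test}(1) gives the upper bound on $R$. The same computation with $\rho=1/\sqrt p$, and Lemma~\ref{lem:test}(2), give $D_p(\lambda/\sqrt p)\le D_1(\lambda)$. The case $p=1$ follows on letting $p\downarrow1$, since $D_p\ge D_1$.

Now suppose $\liminf R(\lambda)>0$, and let $\rho=\lambda'/\lambda\in(0,1)$. Choose $p>1$ with $p\rho^2<1$. By~\eqref{eq:sym}, $D_p(\lambda')$ is bounded, so $\P_{\lambda'}$ is contiguous to $\Q$ by H\"older's inequality. For the reverse direction, let $L_\lambda$ be the density of $\P_\lambda$, so that $L_{\lambda'}=T_\rho L_\lambda$. Let $r=1/(p\rho^2)-1>0$. Since $t^\theta\ge\min(t,1)$, Lemma~\ref{lem:rhc}(1) gives
\[
\|L_{\lambda'}\|_{-r,\Q}\ge\|L_\lambda\|_{\theta,\Q}\ge R(\lambda)^{1/\theta}.
\]
Thus, for every event $E$ and every $t>0$,
\[
\Q(E)\le\Q(L_{\lambda'}<t)+\P_{\lambda'}(E)/t\le t^rR(\lambda)^{-r/\theta}+\P_{\lambda'}(E)/t .
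\]
Letting $n\to\infty$ and then $t\to0$ shows that $\Q$ is contiguous to $\P_{\lambda'}$.
\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
\emph{Finitely supported priors.} Fix $u\ge0$ and put $K(s,s')=\e^{u^2\inner s{s'}}$. On positive functions $w$ on the support of $\nu$, consider
\[
2\,\E\log w(S)-\E\big[w(S)w(S')K(S,S')\big].
\]
This tends to $-\infty$ if some value of $w$ tends to $0$ or $\infty$, so it has a maximizer. The maximizer satisfies the Sinkhorn equations
\begin{equation}\label{eq:sinkhorn}
w(s)\,\E\big[w(S')K(s,S')\big]=1 .
\end{equation}
Thus the measure $\pi^*$ with density $w(s)w(s')K(s,s')$ with respect to $\nu\otimes\nu$ is a coupling. Any coupling $\pi$ has
\[
0\le D_{\rm KL}(\pi\,\|\,\pi^*)=I_\pi(S_1;S_2)-u^2\E_\pi\inner{S_1}{S_2}-2\,\E\log w(S),
\]
with equality at $\pi^*$. Hence $\calE(u)=-2\,\E\log w(S)$. By~\eqref{eq:sinkhorn}, the function $\phi=\E[w(S)\ell_{uS}]$ satisfies
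\[
\E_\Q\phi^2=1,\qquad \E_{P_{us}}\phi=1/w(s).
\]

For the lower bound, take $u=\lambda/\sqrt2$. Lemma~\ref{lem:test}(2) with $p=2$ and $f=\phi^2$ gives
\[
D_1(\lambda)\ge\int2\log\E_{P_{us}}\phi\ \nu(\dd s)=\calE(\lambda/\sqrt2).
\]

For the upper bound, take $u=\lambda$, and let $g$ be the square root of the density of $\P_\lambda$. Two applications of Jensen's inequality, followed by Cauchy--Schwarz, give
\[
D_1(\lambda)=2\,\E_{\P_\lambda}\log g
\le2\int\log\big(w(s)\,\E_{P_{\lambda s}}g\big)\nu(\dd s)+\calE(\lambda)
\le2\log\E_\Q[\phi g]+\calE(\lambda)\le\calE(\lambda).
\]

\emph{General priors.} Let $S^{(k)}$ be the conditional mean of $S$ on the cells of increasing finite partitions that generate the Borel sets. Then $S^{(k)}\to S$ in $L^2$, and $\E[S\mid S^{(k)}]=S^{(k)}$. Let $D_1^{(k)}$ and $\calE^{(k)}$ be the corresponding quantities. It suffices to show that they converge to $D_1$ and $\calE$.

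Relative entropy is lower semicontinuous under weak convergence, so $\liminf D_1^{(k)}\ge D_1$. Mutual information is also lower semicontinuous, and
\begin{equation}\label{eq:MI}
D_1(\lambda)=\tfrac12\lambda^2\,\E\|S\|^2-I(S;X).
\end{equation}
Hence $\limsup D_1^{(k)}\le D_1$.

A coupling of two copies of $S^{(k)}$ lifts to a coupling of two copies of $S$, by drawing each independently from its conditional law. This changes neither term of~\eqref{eq:energy}, so $\calE^{(k)}\le\calE$. Conversely, discretizing both coordinates of a coupling does not increase the mutual information, and changes the mean overlap by $o(1)$ as $k\to\infty$. So $\liminf\calE^{(k)}\ge\calE$. This proves~\eqref{eq:KL}.

\emph{Thresholds.} Let $m(\lambda)=\E\|\E[S\mid X]\|^2$, which is nondecreasing in $\lambda$. By Cauchy--Schwarz, reconstruction is possible exactly when $\liminf m(\lambda)/n>0$. The I-MMSE identity~\cite{GSV} and~\eqref{eq:MI} give $D_1(\lambda)=\int_0^\lambda u\,m(u)\,\dd u$. So, for every $\lambda'>\lambda>0$,
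\[
\frac{2\,\calE(\lambda/\sqrt2)}{\lambda^2}\le\frac{2D_1(\lambda)}{\lambda^2}\le m(\lambda)\le\frac{2D_1(\lambda')}{\lambda'^2-\lambda^2}\le\frac{2\,\calE(\lambda')}{\lambda'^2-\lambda^2}.
\]
The bounds on $\lambda_{\rm rec}$ follow.
\end{proof}

\subsection{Minimax detection and low-degree tests}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}]
The minimax risk is at least the risk under any prior on $\calS$. So the lower bound follows from~\eqref{eq:second} and~\eqref{eq:lower}.

Let $\ell_s^{\le d}$ be the orthogonal projection of $\ell_s$ in $L^2(\Q)$ onto polynomials of degree at most $d$, with $\ell_s^{\le\infty}=\ell_s$. In the orthonormal Hermite basis, the coefficient of $\ell_s$ at the multi-index $\alpha$ is $s^\alpha/\sqrt{\alpha!}$. Therefore
\[
\E_\Q\big[\ell_s^{\le d}\,\ell_{s'}^{\le d}\big]=\sum_{j\le d}\frac{\inner s{s'}^j}{j!}.
\]
Let $\phi$ be the point of least norm in the closed convex hull of $\{\ell_{\rho s}^{\le d}:s\in\calS\}$. Then $\E_\Q\phi^2=\calM_d(\rho\calS)$; call this number $B$, and note that $B\ge1$. By the characterization of the nearest point in a convex set,
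\begin{equation}\label{eq:nearest}
\E_{P_{\rho s}}\phi=\E_\Q\big[\phi\,\ell_{\rho s}^{\le d}\big]\ge B\qquad\text{for all }s\in\calS .
\end{equation}
Put $f=\phi^2/B$. Then $\E_\Q f=1$ and
\[
\|f\|_{1/2,P_{\rho s}}=\big(\E_{P_{\rho s}}|\phi|\big)^2/B\ge B .
\]
Lemma~\ref{lem:test}(1) with $p=2$ gives the upper bound. If $d$ is finite, the statistic $T_\rho f$ is a polynomial of degree at most $2d$.

Finally, let $\nu$ be symmetric with support $\calS$. The function $\phi_\nu=\E\,\ell_{\rho S}^{\le d}$ lies in the closed convex hull. By invariance, its inner product with $\ell_{\rho s}^{\le d}$ is the same for all $s\in\calS$, and so equals $\E_\Q\phi_\nu^2$. Hence $\phi_\nu$ is the point of least norm. Its Hermite coefficients are $\rho^{|\alpha|}\E S^\alpha/\sqrt{\alpha!}$ for $|\alpha|\le d$.
\end{proof}

\subsection{Random graphs and other product spaces}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
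Let $T$ keep each coordinate with probability $\rho$, and otherwise resample it from $Q_e$. Then $T$ preserves $\Q$ and maps $P_s$ to $P_s^\rho$. Put
\[
\beta=\rho+\frac{1-\rho}C,\qquad\rho'=\frac\rho\beta,\qquad\theta=1-\frac1p,\qquad1+r=\frac1{p\rho'} .
\]
Then $r>0$ and $r/(1+r)=a$. We claim that for every $s$ and every $f\ge0$,
\begin{equation}\label{eq:shifted2}
\|Tf\|_{-r,P_s}\ge\|f\|_{\theta,P^\rho_s}.
\end{equation}
As in~\cite{LHV}, we compare the noise with resampling from $P_s$ itself. Fix $s$, and realize the noise on coordinate $e$ as follows.
\begin{itemize}[noitemsep]
\item Suppose $P_{s,e}\le CQ_e$. With probability $\beta$, call $e$ \emph{active}; it is then kept with probability $\rho'$, and otherwise resampled from $P_{s,e}$. With probability $1-\beta$, draw its value from the normalization of the nonnegative measure $Q_e-P_{s,e}/C$.
\item Otherwise $P_{s,e}$ is a point mass, and the input is deterministic. Call $e$ inactive, and draw its value from $\rho P_{s,e}+(1-\rho)Q_e$.
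\end{itemize}
Let $\omega$ record the active set and the values of the inactive coordinates. It is independent of the input. Let $f_\omega$ be $f$ with those values fixed, let $\mu_\omega$ be the marginal of $P_s$ on the active set, and let $T_\omega$ be the resampling operator of Lemma~\ref{lem:rhc}(2) for $\mu_\omega$ and $\rho'$. Then $Tf=\E_\omega T_\omega f_\omega$ on the support of $P_s$. The reverse Minkowski inequality, Lemma~\ref{lem:rhc}(2) and Jensen's inequality give, in turn,
\[
\|Tf\|_{-r,P_s}\ge\E_\omega\|T_\omega f_\omega\|_{-r,\mu_\omega}\ge\E_\omega\|f_\omega\|_{\theta,\mu_\omega}
\ge\big(\E_\omega\E_{\mu_\omega}f_\omega^\theta\big)^{1/\theta}=\|f\|_{\theta,P_s^\rho}.
\]
The last equality holds because $T_\omega$ preserves $\mu_\omega$, so that $\omega$ together with a draw from $\mu_\omega$ gives a sample from $P_s^\rho$. This proves~\eqref{eq:shifted2}.

With~\eqref{eq:shifted2} in place of~\eqref{eq:shifted}, the proof of Lemma~\ref{lem:test}(1) applies to the test $\one\{Tf\ge B^a\}$. The proof of Theorem~\ref{thm:main} then applies with $\dd P_s^\rho/\dd\Q$ in place of $\ell_{\rho\lambda s}$. It used only that lemma and the fact that these densities are locally bounded in $L^p(\Q)$, which is automatic on a finite space.
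\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subgraph}]
On the edges of $H$ the planted law is a point mass, and elsewhere it equals the null law. So we may take $C=1$, and with $p=2$ we have $a=1-2\rho$. The density of $P_H^\rho$ is $\prod_{e\in H}\big(1+\rho(x_e/q-1)\big)$. The inner product in $L^2(\Q)$ of two such densities is
\[
\Big(1+\rho^2\,\frac{1-q}q\Big)^{|H\cap H'|}=(q')^{-|H\cap H'|}.
\]
The same computation with $\rho=1$ shows that the second moment of the planted model is $\calM(q)$. This gives the lower bound, by~\eqref{eq:lower}.

Let $L$ be the average over $H$ of the density of $P_H^\rho$. By symmetry, $\E_{P_H^\rho}L=\E_\Q L^2=\calM(q')$ for every copy $H$. Thus $f=L^2/\calM(q')$ has $\E_\Q f=1$ and $\|f\|_{1/2,P_H^\rho}=\calM(q')$. The test from the previous proof, with $B=\calM(q')$, gives the upper bound.
\end{proof}

\end{document}
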